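\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\title[Control balls without the H\"ormander condition]{Control Balls, Logarithmic Estimates and Smoothness of Heat Kernels without the H\"ormander Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{ex}{Example}

\begin{document}

\begin{abstract}
We prove a ball-box theorem for arbitrary Lipschitz vector fields, with no assumption on commutators and with constants depending only on the dimension. It follows that, for any smooth vector fields, every gain of regularity for the Dirichlet energy forces the corresponding modulus of continuity for the control distance $d$. The converse fails in the smooth category. We prove it for logarithmic gains when the coefficients are built by composition from real-analytic functions and the flat functions $\exp(-t_+^{-p})$. For the sum-of-squares operator $P$ of any such system on a compact manifold, the heat kernel is smooth if and only if $d(x,y)^2\log|x-y|\to0$ as $|x-y|\to0$, and $P-\partial_t^2$ is hypoelliptic if and only if $d(x,y)\log|x-y|\to0$.
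\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Consider smooth real vector fields $X_1,\ldots,X_\nu$ on a closed Riemannian manifold $M$ of dimension $n$, and a smooth positive density $dm$. They determine an energy and a nonnegative self-adjoint operator,
\[
\E(f)=\sum_{j=1}^\nu\int_M|X_jf|^2\,dm,\qquad P=\sum_{j=1}^\nu X_j^\dagger X_j .
\]
Write $\|\cdot\|$ for the $L^2$ norm and put $\Lambda=(1+\nabla^\dagger\nabla)^{1/2}$. Sets on which $\E(f)+\|f\|^2$ is bounded are precompact in $L^2$ exactly when
\begin{equation}\label{eq:gain}
\|w(\Lambda)f\|^2\leq \E(f)+A\|f\|^2\qquad\forall f\in C^\infty(M)
\end{equation}
for some constant $A$ and some nondecreasing unbounded function $w\geq0$. Dall'Ara \cite{dallara} characterized this property for vector fields that are definable in an o-minimal structure and satisfy the H\"ormander condition of a fixed order on a dense set. It holds if and only if no submanifold of positive codimension is tangent to all the $X_j$.

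Precompactness yields global regularity for $P$. Local regularity and smoothness of the heat kernel depend instead on how fast $w$ grows. So we ask: \emph{which geometric property of the vector fields determines the gain $w$ in \eqref{eq:gain}?} When $w$ is a power, the answer is a theorem of Fefferman and Phong \cite{fp}, and it is expressed by the control distance $d$. When the H\"ormander condition fails no power is gained, and the relevant weights are powers of the logarithm.

For these weights we answer the question for all \emph{elementary} vector fields, those whose coefficients are obtained by composing real-analytic functions and the flat functions $\exp(-t_+^{-p})$. We assume no symmetry, no normal form, no bound on the corank, and nothing about the set where the H\"ormander condition fails. In this class we obtain
\begin{align*}
e^{-tP}\text{ has a smooth kernel for all }t>0\quad&\Longleftrightarrow\quad d(x,y)^2\log|x-y|\to0,\\
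P-\partial_t^2\text{ is hypoelliptic on }M\times\R\quad&\Longleftrightarrow\quad d(x,y)\log|x-y|\to0,
\end{align*}
as the Riemannian distance $|x-y|$ tends to $0$. The implications from left to right hold for all smooth vector fields. Both directions rest on a structure theorem for control balls that requires only Lipschitz coefficients.\newline

Section \ref{sec:known} reviews earlier work and explains why some tameness is needed; the relevant example is in Appendix \ref{app:example}. The results for arbitrary vector fields (Theorems \ref{thm:box} and \ref{thm:necessary}) are stated in Section \ref{sec:general} and proved in Sections \ref{sec:proof_box} and \ref{sec:proof_necessary}. The results for elementary vector fields (Theorems \ref{thm:tame} and \ref{thm:heat}) are stated in Section \ref{sec:elementary}. Theorem \ref{thm:tame} is proved in Sections \ref{sec:regular}--\ref{sec:proof_tame}, and Theorem \ref{thm:heat} is deduced from it in Appendix \ref{app:heat}.\newline

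Several ideas are borrowed. The plan of seeking an exact geometric criterion in a tame class containing flat functions comes from \cite{dallara}. Treating exponentials as independent variables is the basic device of the theory of Noetherian functions; see \cite{gk}. The use of a determinant of commutators as a subelliptic multiplier goes back to Kohn's method \cite{kohn}.

\section{Control distance and known results}\label{sec:known}

A \emph{control} is a measurable map $u:[0,r]\to\R^\nu$ with $|u|\leq1$. The \emph{control ball} $B(x,r)$ is the set of endpoints of the solutions of
\begin{equation}\label{eq:ode}
\dot z(\tau)=\sum_ju_j(\tau)X_j(z(\tau)),\qquad z(0)=x,\quad 0\leq\tau\leq r .
\end{equation}
It is compact, by weak compactness of the set of controls. The \emph{control distance} is $d(x,y)=\inf\{r\colon y\in B(x,r)\}\in[0,\infty]$. We put $B(F,r)=\bigcup_{x\in F}B(x,r)$. Closed Riemannian or Euclidean balls are denoted by $D(x,\lambda)$, and $|F|$ is the measure of $F$.

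Under the H\"ormander condition \cite{hormander}, control balls are comparable to boxes spanned by commutators and satisfy the doubling property, by Nagel, Stein and Wainger \cite{nsw}. Fefferman and Phong \cite{fp} proved that \eqref{eq:gain} holds with $w(T)=cT^\epsilon$, $0<\epsilon\leq 1$, for some $c>0$ if and only if $d(x,y)\leq C|x-y|^\epsilon$ near the diagonal. Ball-box theorems are also known under quantitative involutivity assumptions \cite{street}, and for classes of diagonal systems \cite{fl,krss}. In general doubling fails, already for $\partial_x$ and $e^{-1/|x|}\partial_y$.

Logarithms entered the subject through the operator
\[
\partial_x^2+a(x)^2\partial_y^2+\partial_t^2,
\]
where $a$ is smooth, even, nondecreasing for $x\geq 0$, and zero only at $0$. Kusuoka and Stroock \cite[Theorem 8.41]{ks} showed that it is hypoelliptic if and only if $x\log a(x)\to0$ as $x\to0$. Without the term $\partial_t^2$ it is always hypoelliptic \cite{fedii}. Morimoto \cite{morimoto} identified the \emph{superlogarithmic estimate}
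\begin{equation}\label{eq:superlog}
\forall\epsilon>0\ \ \exists A_\epsilon\colon\qquad\|(\log\Lambda)f\|^2\leq\epsilon\,\E(f)+A_\epsilon\|f\|^2
\end{equation}
as a sufficient condition for the hypoellipticity of $P$, and a necessary one for that of $P-\partial_t^2$; see also Christ \cite{christ}. Sharp criteria are known for operators of special form that reduce to Schr\"odinger operators \cite{mm}. Sufficient conditions for hypoellipticity are known when the degeneracy has a controlled exponential rate along a noncharacteristic hypersurface \cite{bm}. We know of no earlier geometric characterization of \eqref{eq:superlog} for systems without such special structure.

The Fefferman--Phong theorem cannot extend to logarithmic weights for all smooth vector fields.

\begin{prp}\label{prp:example}
There are smooth vector fields on $\T^4$ such that
\[
d(x,y)\leq C\exp\Big(-c\sqrt{\log(1/|x-y|)}\Big)
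\]
near the diagonal, although \eqref{eq:gain} fails for every nondecreasing unbounded $w$.
\end{prp}

The reason is that a curve can exploit a set of very small capacity, which the energy does not detect. The same mechanism is familiar from the $\overline\partial$-Neumann problem; see \cite{cf}.

\section{A ball-box theorem and a necessary condition}\label{sec:general}

For the first theorem let $X_1,\ldots,X_\nu$ be Lipschitz vector fields on $\R^n$. Let $\mathsf L$ be a common Lipschitz constant for the fields $\sum_ju_jX_j$ with $|u|\leq1$. Fix $r>0$. A control determines through \eqref{eq:ode} the flow maps $g_\tau:\R^n\to\R^n$, $0\leq\tau\leq r$.

\begin{dfn}\label{dfn:moves}
A family of moves of length $N$, parametrized by a space $Q$, is an expression
\[
\Psi(t)=\big(g^1_{\tau_1(t)}\big)^{\pm1}\circ\cdots\circ\big(g^N_{\tau_N(t)}\big)^{\pm1}\qquad(t\in Q),
\]
where $g^1,\ldots,g^N$ are flows of fixed controls, the signs are fixed, and the functions $\tau_i:Q\to[0,r]$ are continuous.
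\end{dfn}

Clearly $\Psi(t)x\in B(x,Nr)$. A continuous map from a compact rectangular box $Q\subset\R^k$ to $\R^k$ has \emph{degree one over} a set $D$ if the image of $\partial Q$ misses $D$ and the Brouwer degree is $1$ at every point of $D$. Its image then contains $D$.

\begin{thm}[Ball-box theorem for arbitrary vector fields]\label{thm:box}
There is a constant $C$, depending only on $n$, with the following property. Suppose that $C\mathsf Lr\leq1$ and $|B(x,r)|>0$. Then there are $\lambda>0$, a box $Q\subset\R^n$ and a family of moves $\Psi$ on $Q$ of length at most $C$ such that, with $F=\Psi(Q)x$,
\begin{enumerate}
\item $B(x,r)\subseteq F\subseteq B(x,Cr)$;
\item $|B(F,r)|\leq C|F|$;
\item $t\mapsto\Psi(t)x$ has degree one over $D(x,\lambda)$;
\item for a suitable direction, every line in that direction meets $B(F,r)$ in a set of diameter at most $C\lambda$.
\end{enumerate}
\end{thm}

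Property (2) replaces doubling. The ratio $|B(x,2r)|/|B(x,r)|$ may be enormous, but some set lying between $B(x,r)$ and $B(x,Cr)$ grows only by a bounded factor. This gives test functions with Rayleigh quotient $O(r^{-2})$, as in the Euclidean case. Properties (3) and (4) say that $\lambda$ is the thickness of $F$. From these facts we obtain one half of the Fefferman--Phong theorem for every weight and every smooth system.

\begin{thm}[Necessary condition]\label{thm:necessary}
Let $X_1,\ldots,X_\nu$ be smooth vector fields on $M$. There are $C,c>0$ such that, whenever \eqref{eq:gain} holds with $w$ nondecreasing and unbounded,
\[
d(x,y)\leq\frac{C}{w(c/|x-y|)}
\]
for all sufficiently close $x\neq y$. The constants $C,c$ do not depend on $w$ or $A$.
\end{thm}

This is a quantitative form of the generalized Weierstrass counterexample in \cite{dallara}.

\section{The elementary setting}\label{sec:elementary}

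In this section $M$ and its metric are real-analytic. For real $p>0$ define the smooth function
\[
\chi_p(t)=\exp(-t^{-p})\quad(t>0),\qquad\chi_p(t)=0\quad(t\leq0).
\]

\begin{dfn}\label{dfn:elementary}
The vector fields $X_1,\ldots,X_\nu$ are elementary if there are exponents $p_1,\ldots,p_m>0$ and a map $E=(E_1,\ldots,E_m):M\to\R^m$ such that
\begin{gather*}
E_i=\chi_{p_i}\circ h_i,\qquad h_i(x)=H_i(x,E_1(x),\ldots,E_{i-1}(x)),\\
X_j(x)=\mathcal X_j(x,E(x)).
\end{gather*}
Here $H_i(x,e_1,\ldots,e_{i-1})\in\R$ and $\mathcal X_j(x,e)\in T_xM$ are real-analytic on a neighborhood $W\subseteq M\times\R^m$ of the graph of $E$.
\end{dfn}

Thus one may use sums, products, division by nonvanishing functions and arbitrarily nested compositions. Typical coefficients are $e^{-|x|^{-p}}$, $y-e^{-1/x^2}$, $\exp(-(y-e^{-1/x^2})^{-2})$ and the usual bump functions. Elementary vector fields are smooth, and they are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$.

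For $N\geq1$ put
\[
\Theta_N=\sum\det(Y_1,\ldots,Y_n)^2,
\]
where each $Y_i$ runs over the iterated commutators of length at most $N$ and determinants are taken in an orthonormal frame. The zero set of $\Theta_N$ is the $N$-step degeneration locus of \cite{dallara}.

Fix $s>0$. Let $\alpha_{\mathrm{est}}\in[0,\infty]$ be the infimum of the numbers $b>0$ for which
\[
\|(\log\Lambda)^sf\|^2\leq b^2\,\E(f)+A\|f\|^2\qquad\forall f\in C^\infty(M)
\]
holds with some $A$. We compare it with three geometric quantities:
\begin{align*}
\alpha_{\mathrm{dist}}&=\limsup_{|x-y|\to0}\ d(x,y)\Big(\log\frac1{|x-y|}\Big)^s,\\
\alpha_{\mathrm{vol}}&=\limsup_{r\to0}\ \sup_{x\in M}\ r\Big(\log_+\frac1{|B(x,r)|}\Big)^s,\\
\alpha_{\mathrm{det}}&=\limsup_{r\to0}\ \sup_{x\in M}\ r\Big(\log_+\frac1{\max_{B(x,r)}\Theta_N}\Big)^s.
\end{align*}

\begin{thm}[Characterization of logarithmic estimates]\label{thm:tame}
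Let $X_1,\ldots,X_\nu$ be elementary. There is $N_1$ such that, for all $N\geq N_1$ and $s>0$, each of
\[
\alpha_{\mathrm{est}},\quad\alpha_{\mathrm{dist}},\quad\alpha_{\mathrm{vol}},\quad\alpha_{\mathrm{det}}
\]
is bounded by a finite multiple of each of the others. Hence if one of them is finite, or zero, then so are all four.
\end{thm}

A small control ball centered on a submanifold of positive codimension tangent to the $X_j$ lies in $\{\Theta_N=0\}$. So $\alpha_{\mathrm{det}}$ measures how far the system is from the obstruction of \cite{dallara}. The cases $s=\frac12$ and $s=1$ give the results announced in the introduction.

\begin{thm}[Heat kernels and hypoellipticity]\label{thm:heat}
Let $X_1,\ldots,X_\nu$ be elementary. The following are equivalent:
\begin{enumerate}
\item[(a1)] $e^{-tP}$ has a $C^\infty$ kernel for every $t>0$;
\item[(a2)] $e^{-tP}$ has a bounded kernel for every $t>0$;
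\item[(a3)] $d(x,y)^2\log|x-y|\to0$ as $|x-y|\to0$.
\end{enumerate}
The following are also equivalent, and they imply that $P$ is hypoelliptic:
\begin{enumerate}
\item[(b1)] the superlogarithmic estimate \eqref{eq:superlog} holds;
\item[(b2)] $P-\partial_t^2$ is hypoelliptic on $M\times\R$;
\item[(b3)] $d(x,y)\log|x-y|\to0$ as $|x-y|\to0$.
\end{enumerate}
In each list the downward implications hold for all smooth vector fields.
\end{thm}

\begin{ex}
On $(\R/2\pi\mathbb Z)^3$ take $\partial_x$, $(\sin x)^k\partial_y$ and $\exp(-|\sin y|^{-p})\partial_z$. Every small ball of radius $r$ contains a point with $|\sin x|\gtrsim r$ and $|\sin y|\gtrsim r^{k+1}$, while $|y|\leq r^{k+1}$ on $B(0,r)$. So $\alpha_{\mathrm{det}}$ is finite and positive for $s=1/(p(k+1))$. The heat kernel is smooth for all $t>0$ exactly when $p(k+1)<2$, and $P-\partial_t^2$ is hypoelliptic exactly when $p(k+1)<1$.
\end{ex}

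Two questions are not settled here. We do not know whether Theorem \ref{thm:tame} holds for all smooth vector fields definable in an o-minimal structure. We also do not characterize the hypoellipticity of $P$ alone, for which (b3) is not necessary by \cite{fedii}.

\section{Proof of Theorem \ref{thm:box}}\label{sec:proof_box}

The box is built one scale at a time, starting from its longest sides. At each scale a degree argument produces the new directions that commutators would provide in the classical theory.

Suppose that the theorem fails for each $C=1,2,\ldots$ We get a sequence of counterexamples with $x=0$ and $\mathsf Lr\to0$. It suffices to prove (1)--(4) along a subsequence with a bounded constant. The index of the sequence is suppressed, and we pass to subsequences finitely many times. The symbols $O$ and $o$ refer to the sequence, constants do not depend on the index, and statements are meant for large index. Every family of moves below has bounded length.

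By Gronwall's inequality, the members $g$ of such a family satisfy
\begin{equation}\label{eq:T}
gz-gz'=z-z'+o(|z-z'|)
\end{equation}
uniformly. In particular,
\begin{equation}\label{eq:T2}
gg'0=g0+g'0+o(|g'0|),\qquad g^{-1}g'0=g'0-g0+o(|g'0-g0|).
\end{equation}

Let $\mu>0$ depend on the index and let $e$ be a fixed unit vector. A \emph{step of size $\mu$ in the direction $e$} is a family of moves $\gamma(\tau)$, $0\leq\tau\leq1$, such that
\[
\gamma(0)=\id,\qquad\gamma(\tau)0=O(\mu),\qquad\gamma(1)0=a\mu e+o(\mu)
\]
for a constant $a>0$. A step can be repeated: put $\gamma(j+\tau)=\gamma(\tau)\gamma(1)^j$ for integers $j\geq0$, and $\gamma(-t)=\gamma(t)^{-1}$. On a bounded interval this is again a family of moves, being a product of the factors $\gamma(\min\{1,(\pm t-j)_+\})^{\pm1}$. After rescaling $t$, \eqref{eq:T2} gives, for every fixed $K$,
\begin{equation}\label{eq:repeat}
|\gamma(t)0-t\mu e|\leq C\mu\qquad(|t|\leq K),
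\end{equation}
with $C$ independent of $K$.

\subsection*{The induction}
Put $J=4n-2q$. \emph{Stage $q\geq1$} consists of a fixed subspace $V\subseteq\R^n$ of dimension at least $q$, a scale $\lambda>0$, centered boxes $Q_0\subset\cdots\subset Q_J\subset V$, and a family of moves $\Psi$ on $Q_J$ with $\Psi(0)=\id$. Let $\pi$ be the orthogonal projection onto $V$, and set
\[
p(t)=\pi\Psi(t)0,\qquad S_i=B(\Psi(Q_i)0,r),\qquad D_i=\{a\in V\colon\mathrm{dist}(a,\pi S_i)\leq\lambda\}.
\]
We require the following properties.
\begin{enumerate}
\item[(a)] $p^{-1}(D_i)\subseteq\mathrm{int}\,Q_{i+1}$ for $i<J$, and $p$ has degree one over $D_{J-1}$.
\item[(b)] $|z-z'|\leq C_0(\lambda+|\pi^-(z-z')|)$ for $z,z'\in S_J$, where $C_0\geq1$ and $\pi^-$ is the orthogonal projection onto a proper subspace of $V$.
\item[(c)] $|D_J|\leq C|p(Q_q)|$, with Lebesgue measure on $V$.
\item[(d)] Along no subsequence is there a step of size $\lambda$ in a direction orthogonal to $V$.
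\end{enumerate}

If $V=\R^n$, take $Q=Q_q$. By (a) and excision, $p|_Q$ has degree one over $D_0$, which contains $B(0,r)$ and $D(0,\lambda)$. This gives (1) and (3). Since $B(F,r)=S_q\subseteq D_J$, (2) follows from (c), and (4) follows from (b). So it is enough to construct stage $1$, and to construct stage $q+1$ from stage $q$ when $V\neq\R^n$.

\begin{lem}\label{lem:step}
At a stage with $V\neq\R^n$ there is, along a subsequence, a scale $0<\mu=o(\lambda)$ such that
\begin{equation}\label{eq:graph}
|z-z'|\leq C(\mu+|\pi(z-z')|)\qquad(z,z'\in S_{J-2}),
\end{equation}
and there is a step of size $\mu$ in a direction orthogonal to $V$.
\end{lem}

\begin{proof}
Put $\theta=1/(100C_0)$. Call a pair $z,z'\in S_{J-1}$ \emph{admissible} if the segment $[\pi z,\pi z']$ lies in $D_{J-2}$, and \emph{steep} if $|\pi(z-z')|\leq\theta|z-z'|$. Let $\mu$ be the supremum of $|z-z'|$ over steep admissible pairs.

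By (b), a steep pair has $|z-z'|\leq2C_0\lambda$ and hence $|\pi(z-z')|\leq\lambda/50$. So $\theta\mu\leq\lambda/50$, and every steep pair in $S_{J-2}$ is admissible. This gives \eqref{eq:graph}. We have $\mu>0$, since otherwise $B(0,r)$ would lie in a Lipschitz graph over $V$ and be a null set. The definition of $\mu$ also shows that
\begin{equation}\label{eq:short}
z,z'\text{ admissible},\quad|\pi(z-z')|\leq\theta\mu\quad\Longrightarrow\quad|z-z'|\leq\mu.
\end{equation}
It remains to find the step, because $\mu=o(\lambda)$ then follows from $\mu=O(\lambda)$ and (d).

Let $c$ be a path in $D_{J-1}$, defined on a compact interval $I$. Since $p$ has degree one over $D_{J-1}$, the Leray--Schauder continuation theorem \cite{ls} shows that $\{(\tau,t)\in I\times Q_J\colon p(t)=c(\tau)\}$ contains a compact connected set projecting onto $I$. Choose a point of this set over each end of $I$. They can be joined by a path $(\tau(\sigma),t(\sigma))$, $0\leq\sigma\leq1$, in an arbitrarily small neighborhood of the set. We take the neighborhood so small that the resulting errors in $c(\tau)$ and $\Psi(t)0$ are $o(\mu)$, and call such a path a \emph{lift} of $c$. Note that $\Psi(t)0\in S_{J-1}$ whenever $p(t)\in D_{J-2}$, by (a).

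\smallskip
\emph{Case 1: there are $z,z'\in S_{J-1}$ with $\pi z=\pi z'\in D_{J-2}$ and $|z-z'|\geq\mu/10$.}
By \eqref{eq:short}, $|z-z'|\leq\mu$. There is a family of moves $\omega_\tau$, $0\leq\tau\leq1$, such that $\omega_\tau0$ runs from $z$ to $z'$ inside $S_{J-1}$: retract the final control leading to $z$, move in the box $Q_{J-1}$, and run the final control leading to $z'$. Repeat this path forty times, by setting
\[
\Omega_{j+\tau}=\omega_\tau(\omega_0^{-1}\omega_1)^j\qquad(j=0,\ldots,39,\quad0\leq\tau\leq1).
\]
This is $\omega_0$ composed with the repetition of $\omega_0^{-1}\omega_\tau$, so it is a family of moves on $[0,40]$. By \eqref{eq:T2},
\[
\Omega_{j+\tau}0=\omega_\tau0+j(z'-z)+o(\mu).
\]
The path $c(j+\tau)=\pi\omega_\tau0$ is continuous and lies in $D_{J-1}$. Lift it, and put
\[
u_\sigma=\Psi(t(\sigma))^{-1}\Omega_{\tau(\sigma)},\qquad\beta_\sigma=\Omega_{\tau(\sigma)}0-\Psi(t(\sigma))0.
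\]
Then $u_\sigma0=\beta_\sigma+o(|\beta_\sigma|)$ and $\pi\beta_\sigma=o(\mu)$. By \eqref{eq:short}, both $\Psi(t(0))0$ and $\Psi(t(1))0$ are within $\mu$ of $z$. Hence $|\beta_0|\leq\mu$ and $|\beta_1|\geq3\mu-o(\mu)$.

Let $\sigma_1$ be the first time at which $|\beta_\sigma|=2\mu$. For $\sigma\leq\sigma_1$,
\[
u_0^{-1}u_\sigma0=\beta_\sigma-\beta_0+o(\mu)=O(\mu).
\]
Also $|\beta_{\sigma_1}-\beta_0|\geq\mu$. After reparametrization and passage to a subsequence, $u_0^{-1}u_\sigma$ is the required step.

\smallskip
\emph{Case 2: any two points of $S_{J-1}$ over the same point of $D_{J-2}$ are less than $\mu/10$ apart.}
Choose a steep admissible pair with $|z'-z|\geq9\mu/10$. Put $u=\pi(z'-z)$, $e=(z'-z)/|z'-z|$ and $k=\lfloor\lambda/(\theta\mu)\rfloor\geq50$. Since $|u|\leq\theta\mu$, the segment $[0,ku]$ lies in $D_{J-2}$. By (a) we can choose $z_j\in S_{J-1}$ with $\pi z_j=ju$, for $0\leq j\leq k$. By (b), $|z_k-z_0|\leq2C_0\lambda$. So for some $j$,
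\[
(z_{j+1}-z_j)\cdot e\leq2C_0\lambda/k\leq4C_0\theta\mu\leq\mu/10.
\]
Lift the segments $[\pi z,\pi z']$ and $[ju,(j+1)u]$, obtaining paths $t(\sigma)$ and $t'(\sigma)$. By \eqref{eq:short}, the curves $\Psi(t(\sigma))0$ and $\Psi(t'(\sigma))0$ have diameter at most $\mu+o(\mu)$. Their total displacements $\beta$ and $\beta'$ both project to $u$. By the hypothesis of this case they are within $\mu/5$ of $z'-z$ and of $z_{j+1}-z_j$, respectively. Therefore
\[
\pi(\beta-\beta')=0,\qquad(\beta-\beta')\cdot e\geq2\mu/5.
\]
Put $\gamma(\sigma)=\Psi(t(0))^{-1}\Psi(t(\sigma))$, and define $\gamma'$ in the same way from $t'$. By \eqref{eq:T2}, $\gamma'(\sigma)^{-1}\gamma(\sigma)0$ is $O(\mu)$, and it equals $\beta-\beta'+o(\mu)$ at $\sigma=1$. Along a subsequence this is the required step.
\end{proof}

\subsection*{Passing to the next stage}
To start the induction, let $q=0$, $V=Q_i=\{0\}$, $\Psi=\id$ and $\mu=\max\{|z|\colon z\in B(0,r)\}$. Then \eqref{eq:graph} is trivial, and a control reaching a farthest point gives a step of size $\mu$ along a subsequence. In this case the assertions about $V$-components below are void, and $\{0\}$ has measure one. For $q\geq1$, take $\mu$ from Lemma \ref{lem:step}.

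Passing to subsequences, choose orthonormal directions $e_1,\ldots,e_l\perp V$ that admit steps $\gamma_1,\ldots,\gamma_l$ of size $\mu$, until no further one can be added. Then $l\geq1$. Let $V'\cong\R^l$ be their span and $\pi'$ the projection onto it. The objects of stage $q+1$ carry a tilde:
\begin{gather*}
\widetilde V=V\oplus V',\qquad\widetilde\lambda=\mu,\qquad\widetilde Q_i=Q_i\times[-K^{i+1},K^{i+1}]^l\quad(i\leq J-2),\\
\widetilde\Psi(t,t')=\Psi(t)\gamma_1(t_1')\cdots\gamma_l(t_l').
\end{gather*}
The constant $K$ is chosen in a moment. Property (d) holds by construction. By \eqref{eq:T}--\eqref{eq:repeat}, with $C$ independent of $K$,
\begin{equation}\label{eq:near}
|\widetilde\Psi(t,t')0-\Psi(t)0-\mu t'|\leq C\mu,\qquad\widetilde S_i\subseteq S_i+D(0,CK^{i+1}\mu).
\end{equation}

To prove (a), let $i<J-2$ and $a\in\widetilde D_i$. Choose $z_0\in S_i$ with $|a-\widetilde\pi z_0|\leq CK^{i+1}\mu$. On $\widetilde Q_{J-2}$, consider the linear homotopy from $\widetilde p$ to the product map
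\[
(t,t')\longmapsto p(t)+\pi'z_0+\mu t'.
\]
Suppose that one of the maps in the homotopy sends $(t,t')$ to $a$. The $V$-component of this equation gives $|p(t)-\pi z_0|\leq CK^{i+1}\mu\leq\lambda$. So $t\in\mathrm{int}\,Q_{i+1}$, and \eqref{eq:graph} gives $|\Psi(t)0-z_0|\leq CK^{i+1}\mu$. The $V'$-component now gives $|t'|\leq CK^{i+1}$, still with $C$ independent of $K$. Fix $K>C$. Then all such points $(t,t')$ lie in $\mathrm{int}\,\widetilde Q_{i+1}$. The product map has degree one at $a$, by the previous stage and excision, so $\widetilde p$ does too.

Property (b), with $\widetilde\pi^-=\pi$, follows from \eqref{eq:graph} and \eqref{eq:near}.

For (c), note that $\widetilde D_{J-2}$ projects into $D_J$ because $\mu=o(\lambda)$. Its fibers have diameter $O(\mu)$ by \eqref{eq:graph}. So $|\widetilde D_{J-2}|\leq C\mu^l|D_J|$. On the other hand $q<J-2$, so (a) gives $\widetilde p(\widetilde Q_{q+1})\supseteq\widetilde D_q$. This set contains an $l$-dimensional ball of radius $\mu$ over each point of $p(Q_q)$. Hence $|\widetilde p(\widetilde Q_{q+1})|\geq c\mu^l|p(Q_q)|$, and (c) follows. After at most $n$ stages $V=\R^n$, and Theorem \ref{thm:box} is proved. \qed

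\section{Proof of Theorem \ref{thm:necessary}}\label{sec:proof_necessary}

We return to smooth vector fields on $M$. Theorem \ref{thm:box} applies to small balls, uniformly in the center, after cutting off the fields in finitely many charts.

\begin{lem}\label{lem:test}
There are $C,c,r_0>0$ with the following property. Suppose that $r\leq r_0$ and $D(x,\lambda)\not\subseteq B(x,r)$. Then there is a nonzero Lipschitz function $f$, supported in a set $\Omega\subseteq D(x,Cr)$, such that
\[
\E(f)\leq Cr^{-2}\|f\|^2,\qquad|\Omega|\leq C\lambda.
\]
Moreover, for every $g\in L^2$ supported in $\Omega$ and every nondecreasing $w\geq0$,
\begin{equation}\label{eq:uncertainty}
w(c/\lambda)^2\|g\|^2\leq2\|w(\Lambda)g\|^2.
\end{equation}
\end{lem}

\begin{proof}
Work in a chart, and add the constant fields $\delta\partial_1,\ldots,\delta\partial_n$ to the system. This does not change $\mathsf L$. The new ball $B_\delta(x,r)$ has positive measure and lies within $O(\delta)$ of the compact set $B(x,r)$. For small $\delta$ it still does not contain $D(x,\lambda)$.

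Apply Theorem \ref{thm:box} to the enlarged system with radius $\rho=r/C$. By (1) and (3), the resulting thickness is $O(\lambda)$. Put
\[
\Omega=B_\delta(F,\rho),\qquad f=\big(1-d_\delta(\cdot,F)/\rho\big)_+.
\]
Then $f$ is Lipschitz, equals $1$ on $F$, is supported in $\Omega$, and has $|X_jf|\leq1/\rho$ almost everywhere. The energy bound follows from (2).

On each line in the direction given by (4), use the inequality $\sup|u|^2\leq2\int|u||u'|$ for compactly supported $u$. After a cutoff and an integration over the lines we get
\[
\int_\Omega|u|^2\,dm\leq C\lambda\|u\|\,\|\Lambda u\|\qquad(u\in C^\infty(M)).
\]
Taking $u=1$ bounds $|\Omega|$. Next let $u$ be the spectral projection of $g$ to $\{\Lambda\leq c/\lambda\}$. Then $\|u\|^2=\langle g,u\rangle\leq(Cc)^{1/2}\|g\|\|u\|$. For small $c$ this gives $\|u\|^2\leq\frac12\|g\|^2$, and \eqref{eq:uncertainty} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
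By approximation, \eqref{eq:gain} holds for Lipschitz functions. Let $\lambda=|x-y|$ and $r<\min\{r_0,d(x,y)\}$. Lemma \ref{lem:test} gives
\[
\tfrac12w(c/\lambda)^2\leq Cr^{-2}+A.
\]
For small $\lambda$ the term $A$ is absorbed, so $\min\{r_0,d(x,y)\}\leq C/w(c/\lambda)$. The right-hand side is eventually smaller than $r_0$.
\end{proof}

\section{Regular points}\label{sec:regular}

The next three sections prove Theorem \ref{thm:tame}. We first show that, from any starting point, most broken trajectories end at the center of a ball on which a given smooth function is almost constant. Only smoothness is used here.

Given an integer $k\geq2$, let $\ell=k\nu$ and let $j_1,\ldots,j_\ell$ be the list $1,\ldots,\nu$ repeated $k$ times. Put
\[
\Phi(t)=\exp(t_\ell X_{j_\ell})\circ\cdots\circ\exp(t_1X_{j_1})\qquad(t\in\R^\ell).
\]

\begin{lem}\label{lem:regular}
Let $h\in C^\infty(M)$ be real, $k\geq2$ and $\eta,\vartheta>0$. There is $C\geq 1$ with the following property. For every $x\in M$ and $0<R\leq1$, and for all $t\in[0,1]^\ell$ outside a set of measure at most $\vartheta$, the point $y=\Phi(Rt)x$ satisfies
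\[
|h(z)-h(y)|\leq\eta\,(|h(y)|+R^k)\qquad\forall z\in B(y,R/C).
\]
\end{lem}

\begin{proof}
For a word $I=(i_1,\ldots,i_a)$ let $X^I=X_{i_1}\cdots X_{i_a}$, and put
\[
\mathcal N(x)=R^k+\sum_{0\leq|I|<k}R^{|I|}|X^Ih(x)|.
\]
Along solutions of \eqref{eq:ode}, the derivatives of $h$ and of $\mathcal N$ are $O(\mathcal N/R)$. By Gronwall's inequality, $\mathcal N=O(\mathcal N(x))$ on $B(x,(\ell+1)R)$. Thus, with $C'$ independent of $C$,
\begin{equation}\label{eq:osc}
|h(z)-h(y)|\leq\frac{C'}{C}\,\mathcal N(x)\qquad(z\in B(y,R/C)).
\end{equation}

Let $T(t)$ be the Taylor polynomial of degree $k-1$ of $h(\Phi(Rt)x)$ at $t=0$. The remainder is $O(R^k)$ on $[0,1]^\ell$. For $b_1<\cdots<b_a$, the coefficient of $t_{b_1}\cdots t_{b_a}$ is $R^aX_{j_{b_1}}\cdots X_{j_{b_a}}h(x)$. Every word of length less than $k$ occurs in this way. So the sum of the absolute values of the coefficients of $T$ is at least $\mathcal N(x)-R^k$.

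A nonzero polynomial vanishes on a null set, and the unit sphere in the space of polynomials of degree less than $k$ is compact. Hence $|T(t)|\geq c_\vartheta(\mathcal N(x)-R^k)$ outside a set of measure at most $\vartheta$. For such $t$ we have $\mathcal N(x)\leq C_\vartheta(|h(y)|+R^k)$. Now take $C$ large in \eqref{eq:osc}.
\end{proof}

\section{Exact degeneration lemma}\label{sec:exact}

From now on the vector fields are elementary. We use the notation of Definition \ref{dfn:elementary}, with $m\geq1$, and put $K=2/\min_ip_i$. Say that $y$ is \emph{$(\eta,L,\rho)$-regular} if
\[
|h_i(z)-h_i(y)|\leq\eta|h_i(y)|+L^{-K}\qquad\forall z\in B(y,\rho),\quad i=1,\ldots,m.
\]

\begin{lem}[Exact degeneration]\label{lem:exact}
There is $N_1$ such that for each $N\geq N_1$ there are $\eta,\kappa,\rho_0,C_1>0$ with the following property. If $L$ is large enough, $\rho\leq\rho_0$, the point $y$ is $(\eta,L,\rho)$-regular and $\Theta_N(y)\leq e^{-L}$, then
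\[
|B(y,\rho/C_1)|\leq e^{-\kappa L}.
\]
\end{lem}

The proof perturbs the system by an exponentially small amount, on the whole ball, into an analytic system with an invariant submanifold. We use three classical facts.
\begin{enumerate}
\item[(F1)] A decreasing sequence of zero sets of real-analytic functions on a manifold is eventually constant on each compact set. This follows from Frisch's theorem that the analytic functions near a closed cube form a Noetherian ring \cite{frisch}.
\item[(F2)] If $G$ is real-analytic and $\mathcal K$ is compact, there are $C,\beta>0$ such that each $z\in\mathcal K$ with $|G(z)|$ small enough is within $C|G(z)|^\beta$ of a zero of $G$ \cite{loj}.
\item[(F3)] Suppose that the iterated commutators of some real-analytic vector fields do not span the tangent space at a point. Then all controlled trajectories from that point lie in a connected immersed submanifold of positive codimension, hence in a null set \cite{nagano}.
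\end{enumerate}

\begin{proof}
\emph{Step 1: independent variables.}
Fix $A\subseteq\{1,\ldots,m\}$ and let
\[
W_A=\{(x,e,v)\in W\times\R^A\colon e_i=0\text{ for }i\notin A\},\qquad\Pi=\prod_{i\in A}v_iH_i.
\]
On $W_A\setminus\{\Pi=0\}$ define vector fields $\widetilde X_j$ with $M$-component $\mathcal X_j$ and, recursively in $i\in A$,
\[
\widetilde X_jv_i=p_iv_i\,\frac{\widetilde X_jH_i}{H_i},\qquad\widetilde X_je_i=e_i\,\frac{\widetilde X_jv_i}{v_i^2}.
\]
Their coefficients, and those of their commutators, are analytic functions divided by powers of $\Pi$. Form the sum of squared determinants of the $M$-components of the commutators of length at most $N$. Multiply it by a power of $\Pi$ so large that the product $G_N$ is analytic on $W_A$ and vanishes on $\{\Pi=0\}$. The zero sets of the $G_N$ decrease with $N$.

Given constants $a_i\in\R$ and $b_i>0$, put $E_i'=0$ for $i\notin A$ and, recursively for $i\in A$,
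\begin{equation}\label{eq:modified}
h_i'=H_i(x,E_1',\ldots,E_{i-1}'),\qquad v_i'=b_i(h_i')^{p_i},\qquad E_i'=a_ie^{-1/v_i'}.
\end{equation}
On an open subset of $M$ where these formulas make sense and all $h_i'>0$, the \emph{modified fields} $X_j'=\mathcal X_j(x,E')$ are analytic. By the chain rule, the map $\iota=(\id,E',v')$ relates $X_j'$ to $\widetilde X_j$. So $G_N\circ\iota$ is a power of $\Pi\circ\iota$ times the function $\Theta_N$ of the modified system.

Let $\mathcal K_A\subset W_A$ be the compact set where $(x,e)$ lies in a fixed compact neighborhood of the graph of $E$ in $W$ and $|v_i|\leq1+\max_M|h_i|^{p_i}$. By (F1), choose $N_1$ such that, for every $A$, the zero sets of the $G_N$ with $N\geq N_1$ coincide on a fixed neighborhood of $\mathcal K_A$. Fix $N\geq N_1$.

\smallskip
\emph{Step 2: removing the negligible exponentials.}
Let $y$ be as in the statement, with $\eta$ small. Let $U$ be the open $L^{-K}$-neighborhood of $B(y,\rho)$, and
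\[
A=\{i\colon h_i(y)\geq L^{-1/p_i}\}.
\]
For large $L$, regularity gives on $U$
\[
|h_i/h_i(y)-1|\leq2\eta\quad(i\in A),\qquad h_i\leq(1+2\eta)L^{-1/p_i}\quad(i\notin A).
\]
Hence $\|E_i\|_{C^N(U)}=O(e^{-L/2})$ for $i\notin A$.

Denote by a superscript $0$ the modified system with $a_i=b_i=1$. Since the $\chi_{p_i}$ are smooth, induction on $i$ shows that it is defined on $U$, and that $h_i^0,E_i^0,X_j^0$ differ from $h_i,E_i,X_j$ by $O(e^{-L/2})$ in $C^N(U)$. In particular, for $i\in A$,
\begin{equation}\label{eq:slow}
h_i^0\geq\tfrac12L^{-1/p_i},\qquad\Big|\frac1{v_i^0(z)}-\frac1{v_i^0(z')}\Big|\leq C_2\eta L\qquad(z,z'\in U),
\end{equation}
where $C_2$ depends only on the exponents $p_i$.

\smallskip
\emph{Step 3: an exactly degenerate system.}
The point $\widetilde y=(y,E^0(y),v^0(y))$ lies in $\mathcal K_A$, and $G_N(\widetilde y)=O(e^{-L/2})$. By (F2) there is a zero $\widetilde y'$ of $G_N$ within distance $e^{-\sigma L}$ of $\widetilde y$, where $\sigma\in(0,1)$ does not depend on $\eta$. By the choice of $N_1$, all the functions $G_{N'}$ vanish at $\widetilde y'$. By \eqref{eq:slow}, $H_i$ and $v_i$ are positive there for $i\in A$. Let $y'\in U$ be the projection of $\widetilde y'$ to $M$.

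Fix $\eta$ so small that also $C_2\eta<\sigma/(2m)$. Choose $b_i$ and $a_i$ in \eqref{eq:modified} successively so that $\iota(y')=\widetilde y'$. We claim that this modified system is defined on all of $U$, and that
\begin{equation}\label{eq:close}
|E_i'-E_i^0|\leq\delta_i:=\exp\Big(-\Big(1-\frac{i}{2m}\Big)\sigma L\Big)\qquad\text{on }U.
\end{equation}
There is nothing to prove for $i\notin A$. Let $i\in A$ and assume the claim for smaller indices. Then $h_i'-h_i^0=O(\delta_{i-1})$, so $h_i'>0$ on $U$. The lower bound in \eqref{eq:slow} gives
\[
b_i=1+O(L^C\delta_{i-1}),\qquad\frac1{v_i'}-\frac1{v_i^0}=O(L^C\delta_{i-1}).
\]
Also $E_i'(y')-E_i^0(y')=O(\delta_0)$. Now
\[
E_i'(z)=E_i'(y')\exp\Big(\frac1{v_i'(y')}-\frac1{v_i'(z)}\Big),
\]
and the same identity holds for $E_i^0$ and $v_i^0$. Subtracting and using \eqref{eq:slow}, we get
\[
E_i'-E_i^0=O(L^C\delta_{i-1}e^{C_2\eta L}).
\]
This proves \eqref{eq:close} for large $L$.

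We have obtained analytic vector fields $X_j'$ on $U$ with $X_j'-X_j=O(e^{-\sigma L/2})$, whose commutators of all lengths fail to span $T_{y'}M$.

\smallskip
\emph{Step 4: the ball is thin.}
Run a control of duration at most $\rho$ with the fields $X_j$ from $y$, and with the fields $X_j'$ from $y'$. Gronwall's inequality, with the Lipschitz constant of the $X_j$, shows that the two trajectories stay within $\epsilon=Ce^{-\sigma L/2}$ of each other. In particular the second one stays in $U$.

Work in a chart and let $C_1$ be the constant of Theorem \ref{thm:box}. We may assume $|B(y,\rho/C_1)|>0$. Let $\Psi$ and $\lambda$ be given by that theorem for this ball. Let $\Psi'(t)y'$ be obtained from the expression for $\Psi$ by using the same controls with the fields $X_j'$. This point depends continuously on $t$, and it is within $\epsilon$ of $\Psi(t)y$.

If $\lambda>2\epsilon$, property (3) and homotopy invariance of the degree show that $t\mapsto\Psi'(t)y'$ covers $D(y,\lambda/2)$. This contradicts (F3). So $\lambda\leq2\epsilon$, and property (4) gives $|B(y,\rho/C_1)|=O(\epsilon)$. The lemma follows with $\kappa=\sigma/3$.
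\end{proof}

\section{Proof of Theorem \ref{thm:tame}}\label{sec:proof_tame}

Fix $N\geq N_1$ and $s>0$, and write $\Theta=\Theta_N$. Kohn's commutator estimate \cite{kohn}, which needs no spanning hypothesis, gives $\gamma\in(0,1]$ such that
\[
\|\Lambda^{\gamma-1}Yf\|^2\leq C(\E(f)+\|f\|^2)
\]
for every commutator $Y$ of length at most $N$. By Cramer's rule, $\Theta$ times any smooth vector field is a combination of these commutators with smooth coefficients. Hence
\begin{equation}\label{eq:kohn}
\|\Lambda^\gamma(\Theta f)\|^2\leq C(\E(f)+\|f\|^2).
\end{equation}

\subsection*{The inequalities valid for all smooth vector fields}
Theorem \ref{thm:necessary}, with $w(T)=b^{-1}(\log_+T)^s$, gives $\alpha_{\mathrm{dist}}\leq C\alpha_{\mathrm{est}}$.

If $\alpha_{\mathrm{dist}}<a$, then $B(x,r)\supseteq D(x,\exp(-(a/r)^{1/s}))$ for all small $r$. So $\alpha_{\mathrm{vol}}\leq n^s\alpha_{\mathrm{dist}}$.

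Suppose that $\alpha_{\mathrm{det}}<a$. For small $r$, each ball $B(x,r)$ contains a point $y$ with $\Theta(y)\geq\epsilon:=\exp(-(a/r)^{1/s})$. Let $r'=c\epsilon\leq r$, and suppose that $D(y,\lambda)\not\subseteq B(y,r')$. For small $c$ we have $\Theta\geq\epsilon/2$ on the support of the function $f$ given by Lemma \ref{lem:test}. By \eqref{eq:uncertainty} and \eqref{eq:kohn},
\[
\epsilon\|f\|\leq2\|\Theta f\|\leq C\lambda^\gamma\|\Lambda^\gamma(\Theta f)\|\leq C\lambda^\gamma\epsilon^{-1}\|f\|.
\]
Thus $B(x,2r)$ contains a Riemannian ball of radius $c\epsilon^{2/\gamma}$. This proves $\alpha_{\mathrm{vol}}\leq C\alpha_{\mathrm{det}}$.

\subsection*{The converse inequalities}
It remains to bound $\alpha_{\mathrm{det}}$ and $\alpha_{\mathrm{est}}$ by $C\alpha_{\mathrm{vol}}$. Let $\alpha_{\mathrm{vol}}<a<\infty$. The constants $C$ below do not depend on $a$, although the meaning of ``$L$ large'' does. With the constants of Lemma \ref{lem:exact}, put $\rho=C_1a(\kappa L)^{-s}$. For large $L$ we have $|B(y,\rho/C_1)|>e^{-\kappa L}$ for all $y$. So $\Theta(y)>e^{-L}$ at every $(\eta,L,\rho)$-regular point.

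Apply Lemma \ref{lem:regular} to $h_1,\ldots,h_m$, with $\vartheta=1/(2m)$, an integer $k>1+K/s$, and $R=C\rho$. For large $L$ we have $\eta R^k\leq L^{-K}$. Therefore, for every $x\in M$,
\begin{equation}\label{eq:half}
\big|\{t\in[0,1]^\ell\colon\Theta(\Phi(Rt)x)>e^{-L}\}\big|\geq\tfrac12,\qquad R=CaL^{-s}.
\end{equation}
Since $\Phi(Rt)x\in B(x,\ell R)$, this gives $\alpha_{\mathrm{det}}\leq Ca$.

For $t$ in the set in \eqref{eq:half},
\[
|f(x)|^2\leq2|f(x)-f(\Phi(Rt)x)|^2+2e^{2L}|(\Theta f)(\Phi(Rt)x)|^2.
\]
The flows have bounded Jacobians, so a telescoping sum gives $\|f\circ\Phi(Rt)-f\|^2\leq CR^2\E(f)$. Integrating in $t$ and $x$, we find
\begin{equation}\label{eq:poincare}
\|f\|^2\leq Ca^2L^{-2s}\,\E(f)+Ce^{2L}\|\Theta f\|^2.
\end{equation}

Take a smooth dyadic partition $\sum_{j\geq0}\beta_j^2=1$ of $[1,\infty)$, with $\beta_j$ supported in $[2^{j-1},2^{j+1}]$, and put $f_j=\beta_j(\Lambda)f$. By \eqref{eq:kohn},
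\[
\|\Theta f_j\|^2\leq\|\Lambda^\gamma(\Theta f_j)\|\,\|\Lambda^{-\gamma}(\Theta f_j)\|\leq C2^{-\gamma j}(\E(f_j)+\|f_j\|^2).
\]
Apply \eqref{eq:poincare} to $f_j$ with $e^{2L}=2^{\gamma j/2}$. For all large $j$ the last term is absorbed, and
\[
(j+1)^{2s}\|f_j\|^2\leq Ca^2\,\E(f_j).
\]
The operators $\sum_j\pm\beta_j(\Lambda)$ form a bounded family of pseudodifferential operators of order $0$. Their commutators with $X_i$ are therefore uniformly bounded on $L^2$. Averaging over the signs gives $\sum_j\|[X_i,\beta_j(\Lambda)]f\|^2\leq C\|f\|^2$, and so $\sum_j\E(f_j)\leq2\E(f)+C\|f\|^2$. Summing over $j$, we obtain
\[
\|(\log\Lambda)^sf\|^2\leq Ca^2\,\E(f)+A_a\|f\|^2.
\]
Thus $\alpha_{\mathrm{est}}\leq Ca$, and Theorem \ref{thm:tame} is proved. \qed

\appendix

\section{Proof of Proposition \ref{prp:example}}\label{app:example}

Use coordinates $(x',x_4)\in\T^3\times\T$, where $\T=\R/\mathbb Z$. Let $0\leq\varphi\leq1$ be smooth, supported in the unit ball of $\R^3$, and equal to $1$ on the ball of radius $\frac12$. Put
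\[
\varphi_k(x')=\sum_{a\in2^{-k}\mathbb Z^3}\varphi(2^{6k}(x'-a)),\qquad\psi_k(x')=\sum_{a\in2^{-k}\mathbb Z^3}\varphi(2^{6k-1}(x'-a)).
\]
The function $g=\sum_{k\geq k_0}2^{-k^2}\varphi_k$ is smooth. Take the vector fields $\partial_1,\partial_2,\partial_3$ and $g\,\partial_4$.

Two points at distance at most $2^{-k^2-k}$ can be joined in time $O(2^{-k})$: move to a nearest point of the lattice $2^{-k}\mathbb Z^3$, adjust $x_4$ there, and move to the target. This gives the bound on $d$.

On the other hand, $\|\psi_k\|_{H^1}^2=O(2^{-3k})$. For large $k_0$, the function $u=(1-\sum_{k\geq k_0}\psi_k)_+$ is thus a nonzero element of $H^1(\T^3)$, and $gu=0$. The functions $u(x')e^{2\pi ijx_4}$, $j\in\mathbb Z$, are orthogonal and have the same norm and the same energy. This is incompatible with \eqref{eq:gain}. \qed

\section{Heat kernels and hypoellipticity}\label{app:heat}

We prove Theorem \ref{thm:heat}. Conditions (a3) and (b3) say that $\alpha_{\mathrm{dist}}=0$ for $s=\frac12$ and for $s=1$, respectively. The implication (a1)$\Rightarrow$(a2) is trivial, and (b3)$\Rightarrow$(b1) is contained in Theorem \ref{thm:tame}.\newline

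(b1)$\Rightarrow$(b2). We use the following theorem of Morimoto \cite{morimoto}; see also \cite{christ}. \emph{Let $Y_1,\ldots,Y_k$ be smooth real vector fields on an open subset of a Euclidean space. Suppose that, for each $\epsilon>0$ and each compact subset,
\[
\|(\log\langle D\rangle)u\|^2\leq\epsilon\sum_j\|Y_ju\|^2+C\|u\|^2
\]
for all smooth $u$ supported in that subset. Then $\sum_jY_j^\dagger Y_j$ is hypoelliptic.} Since $\log\langle(\xi,\tau)\rangle\leq\log\langle\xi\rangle+\log\langle\tau\rangle$, condition (b1) gives this hypothesis in charts for $X_1,\ldots,X_\nu,\partial_t$. Applying (b2) to distributions independent of $t$ shows that $P$ is hypoelliptic.\newline

(a2)$\Rightarrow$(a3) and (b2)$\Rightarrow$(b3). Put $T_t=\exp(-tP^{1/(2s)})$, with $s=\frac12$ and $s=1$ respectively. In both cases $T_t$ is bounded from $L^1$ to $L^\infty$ for every $t>0$. In the first case this is the hypothesis. In the second, for $f\in L^2$ the function $T_tf$ solves $(P-\partial_t^2)u=0$ for $t>0$, so it is smooth. By the closed graph theorem $T_t:L^2\to L^\infty$ is bounded, and duality and the semigroup property give the assertion.

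Let $\lambda=|x-y|$ and $r<\min\{r_0,d(x,y)\}$. Take $f$ from Lemma \ref{lem:test}, with $\|f\|=1$. The function $\xi\mapsto\exp(-t\xi^{1/(2s)})$ is convex and decreasing, so Jensen's inequality for the spectral measure of $f$ gives
\[
\exp(-Ctr^{-1/s})\leq\langle T_tf,f\rangle\leq C_t\|f\|_{L^1}^2\leq C_t'\lambda.
\]
Letting $\lambda\to0$, we get $\alpha_{\mathrm{dist}}\leq(Ct)^s$. Since $t>0$ is arbitrary, $\alpha_{\mathrm{dist}}=0$. This argument used only the smoothness of the vector fields.\newline

(a3)$\Rightarrow$(a1). By Theorem \ref{thm:tame}, $\alpha_{\mathrm{est}}=0$ for $s=\frac12$. Fix an integer $k\geq1$. For $0\leq t\leq1$ and $0<\delta\leq1$ put
\[
S=\Lambda^{kt}(1+\delta\Lambda)^{-k-2}.
\]
The operators $SX_jS^{-1}-X_j$ and $SX_j^\dagger S^{-1}-X_j^\dagger$ are bounded on $L^2$, uniformly in $t$ and $\delta$. To see this, expand $(1+\delta\Lambda)^{k+2}$ binomially and use that $[\Lambda^a,X_j]$ and $[\Lambda^a,X_j^\dagger]$ have order $a$.

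Let $f\in L^2$, $u=e^{-tP}f$ and $v=Su\in H^2$. Then
\[
\mathrm{Re}\,\langle SPu,v\rangle\geq\tfrac12\E(v)-C\|v\|^2.
\]
Hence, for $t>0$,
\[
\frac{d}{dt}\|v\|^2\leq2k\|(\log\Lambda)^{1/2}v\|^2-\E(v)+2C\|v\|^2\leq C_k\|v\|^2,
\]
where the last inequality uses $\alpha_{\mathrm{est}}=0$. Integrating and letting $\delta\to0$, we see that $e^{-tP}$ maps $L^2$ boundedly to $H^{kt}$. Since $k$ is arbitrary, it maps $L^2$ to every Sobolev space. By self-adjointness and the semigroup property it maps every Sobolev space to every other one, so its kernel is smooth. \qed

\begin{thebibliography}{99}

\bibitem{bm} D. R. Bell and S.-E. A. Mohammed, \emph{An extension of H\"ormander's theorem for infinitely degenerate second-order operators}, Duke Math. J. 78 (1995), 453--475.

\bibitem{christ} M. Christ, \emph{Hypoellipticity in the infinitely degenerate regime}, in: Complex Analysis and Geometry (Columbus, OH, 1999), de Gruyter, 2001, 59--84.

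\bibitem{cf} M. Christ and S. Fu, \emph{Compactness in the $\overline\partial$-Neumann problem, magnetic Schr\"odinger operators, and the Aharonov--Bohm effect}, Adv. Math. 197 (2005), 1--40.

\bibitem{dallara} G. M. Dall'Ara, \emph{On generalized Dirichlet integrals in the smooth and in the o-minimal setting}, arXiv:2411.19540.

\bibitem{fedii} V. S. Fedi\u{\i}, \emph{On a criterion for hypoellipticity}, Math. USSR Sb. 14 (1971), 15--45.

\bibitem{fp} C. Fefferman and D. H. Phong, \emph{Subelliptic eigenvalue problems}, in: Conference on Harmonic Analysis in Honor of Antoni Zygmund, Wadsworth, 1983, 590--606.

\bibitem{fl} B. Franchi and E. Lanconelli, \emph{H\"older regularity theorem for a class of linear nonuniformly elliptic operators with measurable coefficients}, Ann. Scuola Norm. Sup. Pisa 10 (1983), 523--541.

\bibitem{frisch} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. 4 (1967), 118--138.

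\bibitem{gk} A. Gabrielov and A. Khovanskii, \emph{Multiplicity of a Noetherian intersection}, in: Geometry of Differential Equations, Amer. Math. Soc. Transl. Ser. 2, 186 (1998), 119--130.

\bibitem{hormander} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967), 147--171.

\bibitem{kohn} J. J. Kohn, \emph{Pseudo-differential operators and hypoellipticity}, Proc. Sympos. Pure Math. 23 (1973), 61--69.

\bibitem{krss} L. Korobenko, C. Rios, E. Sawyer and R. Shen, \emph{Local boundedness, maximum principles, and continuity of solutions to infinitely degenerate elliptic equations with rough coefficients}, Mem. Amer. Math. Soc. 269 (2021).

\bibitem{ks} S. Kusuoka and D. Stroock, \emph{Applications of the Malliavin calculus. II}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 32 (1985), 1--76.

\bibitem{ls} J. Leray and J. Schauder, \emph{Topologie et \'equations fonctionnelles}, Ann. Sci. \'Ecole Norm. Sup. 51 (1934), 45--78.

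\bibitem{loj} S. \L ojasiewicz, \emph{Sur le probl\`eme de la division}, Studia Math. 18 (1959), 87--136.

\bibitem{morimoto} Y. Morimoto, \emph{A criterion for hypoellipticity of second order differential operators}, Osaka J. Math. 24 (1987), 651--675.

\bibitem{mm} Y. Morimoto and T. Morioka, \emph{The positivity of Schr\"odinger operators and the hypoellipticity of second order degenerate elliptic operators}, Bull. Sci. Math. 121 (1997), 507--547.

\bibitem{nagano} T. Nagano, \emph{Linear differential systems with singularities and an application to transitive Lie algebras}, J. Math. Soc. Japan 18 (1966), 398--404.

\bibitem{nsw} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. 155 (1985), 103--147.

\bibitem{street} B. Street, \emph{Multi-parameter Carnot--Carath\'eodory balls and the theorem of Frobenius}, Rev. Mat. Iberoam. 27 (2011), 645--732.

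\end{thebibliography}

\end{document}
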